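\documentclass[leqno,10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newenvironment{pf}[1][]{\noindent{\sc Proof#1}.\enspace}{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\D}{\Delta}
\newcommand{\rb}{\bar\rho}
\newcommand{\tO}{\widetilde O}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lessapprox}
\newcommand{\ev}{{\rm ev}}
\newcommand{\od}{{\rm od}}
\newcommand{\sw}{\mathsf w}
\newcommand{\sk}{\mathsf k}
\newcommand{\cL}{\mathcal L}
\newcommand{\fL}{\mathfrak L}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Entire Solutions of the Nonlinear Schr\"odinger Equation\\ along Minimal Surfaces of Finite Total Curvature}
\author{Claude}
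\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\sc abstract}. We study bounded positive solutions of
$$\D u-u+u^p=0\quad\hbox{in }\R^3,\qquad p>1 .$$
Let $M$ be a complete embedded minimal surface of finite total curvature whose ends diverge from each other. Suppose that the symmetries of $M$ exclude Jacobi fields which vanish at infinity. We prove that for every small $\e>0$ there is a solution concentrated along $\e^{-1}M$, with the one-dimensional ground state as its normal profile. The result applies to the Costa--Hoffman--Meeks surfaces of every genus. No gap condition on $\e$ is needed, although the profile is unstable.

\begin{center}
{\it Key Words:} nonlinear Schr\"odinger equation, entire solutions, minimal surfaces, resonance.

\medskip
{\bf AMS subject classification: 35J61, 35B08, 35B25, 35B34, 53A10}
\end{center}

\section{Introduction}

This paper is about the problem
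\begin{equation}\label{nls}
\D u-u+u^p=0,\qquad u>0\qquad\hbox{in }\R^3,
\end{equation}
with $p>1$, which describes standing waves of the focusing nonlinear Schr\"odinger equation. Solutions which decay at infinity are radial, and there is at most one up to translation, see \cite{gnn,kw}. The simplest solution which does not decay is the planar layer $w(x_3)$, where
\begin{equation}\label{w}
w''-w+w^p=0,\qquad w>0,\qquad w'(0)=0,\qquad w(\pm\infty)=0 .
\end{equation}
We ask whether the plane $\{x_3=0\}$ can be replaced by a complete minimal surface with non-trivial topology.

For the Allen--Cahn equation the answer is known. Del Pino, Kowalczyk and Wei \cite{dkw} constructed entire solutions with a transition layer near a large dilation of any non-degenerate embedded minimal surface of finite total curvature. The relation of both equations to geometry is surveyed in \cite{wei}.

For \eqref{nls} and its analogues in other dimensions, Dancer \cite{da} found periodic solutions, and Malchiodi \cite{ma} found solutions made of spikes along three half-lines. In the plane, del Pino, Kowalczyk, Pacard and Wei \cite{dkpw} built solutions with several almost parallel layers, and Santra and Wei \cite{sw} combined a layer with spikes. Concentration on {\em compact} submanifolds, in the presence of a boundary or a potential, was obtained in \cite{amn,mm,dkw0,wwy,msy} among other works. Outside the radial setting, these results require the small parameter to avoid a set of resonant values. To our knowledge, no solution of \eqref{nls} modeled on a minimal surface of positive genus was known.

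Let $M\subset\R^3$ be a complete, connected, embedded, non-flat minimal surface of finite total curvature. Write $x=(x',x_3)$ and $r=|x'|$. By \cite{sc}, after a rotation $M\cap\{r>R_0\}$ consists of finitely many graphs
\begin{equation}\label{ends}
x_3=a_i\log r+b_i+O(r^{-1}),\qquad i=1,\dots,l,
\end{equation}
and these expansions can be differentiated. A {\em Jacobi field} is a solution of $\D_Mh+|A|^2h=0$, where $A$ is the shape operator. We make two assumptions.
\begin{itemize}
\item[(H1)] The numbers $a_1,\dots,a_l$ are distinct.
\item[(H2)] $M$ is invariant under a finite group $\Gamma\subset O(2)$ acting on $x'$, and zero is the only $\Gamma$-invariant Jacobi field which tends to zero at infinity.
\end{itemize}

\begin{thm}\label{main}
Let $p>1$ and let $M$ satisfy {\rm(H1)} and {\rm(H2)}. There is $\e_0>0$ such that, for every $\e\in(0,\e_0)$, problem \eqref{nls} has a smooth, bounded, $\Gamma$-invariant solution $u_\e$ with
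$$\big|u_\e(x)-w\big({\rm dist}(x,\Sigma_\e)\big)\big|\le\e\,(1+\e|x'|)^{-1/2}\qquad\hbox{for all }x\in\R^3 .$$
Here $\Sigma_\e$ is an embedded surface, the normal graph over $\e^{-1}M$ of a function $h_\e$ with $|h_\e|\le\e^{1/2}\log(2+\e r)$. Within distance $|\log\e|$ of $\Sigma_\e$, the gradient of the above difference is $O(\e)$.
\end{thm}

Following \cite{dkw}, call $M$ {\em non-degenerate} if its bounded Jacobi fields all come from translations and from rotation about the $x_3$-axis. If $M$ is non-degenerate and $\Gamma$ contains two distinct reflections, then (H2) holds. Indeed, averaging over $\Gamma$ leaves only the vertical translation, whose Jacobi field does not decay. The Costa--Hoffman--Meeks surfaces \cite{co,hm} have such symmetries and satisfy (H1). They are non-degenerate by results of Nayatani \cite{na} and Morabito \cite{mo}. Since $w'\ne0$ away from the origin, we obtain the following.

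\begin{cor}
Let $p>1$, let $g\ge1$ be an integer and let $0<c<w(0)$. Then \eqref{nls} has bounded solutions concentrated along dilations of the Costa--Hoffman--Meeks surface of genus $g$, for which $\{u=c\}$ consists of two smooth surfaces of genus $g$ with three ends each.
\end{cor}

Horizontal translations always give decaying Jacobi fields, so (H2) does require some symmetry. Unlike \cite{dkw}, we do not treat surfaces without symmetry or with parallel ends.

\medskip
Let us explain the difficulty. In contrast with the Allen--Cahn profile, $w$ has an unstable eigenfunction $Z$. The component of the solution along $Z$ satisfies, after scaling, an equation of the form
\begin{equation}\label{model}
\D e+e+c\,e^2+\dots=F\qquad\hbox{on }\e^{-1}M,\qquad c\ne0 .
\end{equation}
On a compact surface one can choose $\e$ so that $1$ is not too close to the spectrum of $-\D$. Here $1$ lies in the continuous spectrum for every $\e$, and three problems arise.

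First, $M$ has trapped geodesics, along which waves could accumulate. Since the curvature is non-positive, a theorem of Dyatlov, Jin and Nonnenmacher \cite{djn} gives a right inverse of $\D+1$ with norm polynomial in $\e^{-1}$. We compensate for this loss with approximate solutions of arbitrarily high order, as is done in \cite{mm,mmw} for compact interfaces.

Second, $e$ decays only like $r^{-1/2}$ on the ends, so the quadratic and cubic terms in \eqref{model} are not perturbations. The existence results for planar nonlinear Helmholtz equations in \cite{ev,ghsz,mmp} need much higher powers or radial symmetry. We remove the quadratic term by a normal form, in the spirit of \cite{sh}. As in \cite{hn}, we let the norms grow slowly with $r$ and recover the sharp decay afterwards from an ordinary differential equation.

Third, the normal form is singular. A wave with angular frequency $m$ sees the rest of the solution as an oscillating potential of size $r^{-1/2}$, and it roughly solves
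$$y''+\Big(1-\frac{m^2}{r^2}+\delta r^{-1/2}\cos r\Big)y=0 .$$
This equation passes through a parametric resonance at $r=2|m|/\sqrt3$. We use a weight, depending on $r$ and $m$, which drops across this radius. It plays the same role as the ghost weight of Alinhac \cite{al}.

\medskip
Section \ref{s2} contains the notation, the geometry and the linear theory. In Section \ref{s3} we build approximate solutions and analyze \eqref{model} on the ends. Section \ref{s4} completes the proof of Theorem \ref{main}.

\section{Notation and preliminaries}\label{s2}

\begin{center}{\bf Notation and conventions}\end{center}

We set $\Sigma=\e^{-1}M$. Its metric, unit normal, shape operator, connection and Laplacian are $g,\nu,A=-d\nu,\n,\D$. Points of $\Sigma\times\R$ are written $(y,t)$, and $\phi^\ev,\phi^\od$ are the even and odd parts of $\phi$ in $t$. The norm of $L^2(\Sigma)$ is $\|\cdot\|$. On each end we use the coordinates $x'$, or the polar coordinates $(r,\theta)$, and $\D_0$ is the flat Laplacian in these coordinates. We put
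$$\rho=(\e^{-2}+r^2)^{1/2},\quad\rb=\e\rho,\quad\sigma=\tfrac1{100},\quad s=\tfrac12+\sigma,\quad s_0=\tfrac12+\tfrac\sigma2,\quad\alpha=\tfrac25 .$$
We fix a smooth even function $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. All unknowns and data are $\Gamma$-invariant. Our solution operators preserve this property, after averaging over $\Gamma$ if necessary.

An integer $n\ge1$, the order of approximation, is fixed throughout and will be chosen in Section \ref{s4}. We always take $\e$ small, depending on $n$. We write $a\ls b$ if $a\le Cb$ with $C$ independent of $\e$. We write
$$a\la b\qquad\hbox{if}\qquad a\le C\e^{-d}\,b\quad\hbox{with an exponent $d$ independent of $n$.}$$
In such estimates fixed powers of $\rho$ and of $\rb$ are interchangeable.

For a positive weight $\sw(y)$, the notation $\phi=\tO(\sw)$ means that
$$|\n^j\pa_t^i\phi|\le C(\log\rho)^C\rho^{-j}\sw\qquad\hbox{for all }i,j,$$
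with $C$ depending on $i,j$ but not on $\e$. We write $\phi=\tO_w(\sw)$ if $w^{-c}\phi=\tO(\sw)$ for every $c\in(0,1)$.

\subsection{Some properties of the homoclinic solution $w$}

The positive function $w^{(p+1)/2}$ is an eigenfunction of $\pa_t^2-1+pw^{p-1}$, with eigenvalue $\gamma^{-2}:=(p-1)(p+3)/4$. After a fixed dilation, which only changes $\e$ by a constant factor, we write \eqref{nls} as
$$\D_{\R^3}u+f(u)=0,\qquad f(u)=\gamma^2(u^p-u).$$
From now on $w$ is the dilated profile, which is comparable to $e^{-\gamma|t|}$. The two largest eigenvalues of $\pa_t^2+f'(w)$ are $1$ and $0$. Their eigenfunctions are $Z=cw^{(p+1)/2}$, normalized in $L^2(\R)$, and $w'$. Define
$$b(\phi)=\frac{\int\phi\,w'\,dt}{\int(w')^2dt},\qquad L\phi=\pa_t^2\phi+f'(w)\phi-b(\phi)w',\qquad\cL=\D+L,\qquad\cL_0=\D_0+L .$$
Then $L$ preserves parity, $LZ=Z$, and $L$ is negative definite on $Z^\perp$. In particular $L$ is invertible.

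Choose $\mathsf n\in C_c^\infty(\R)$ with $\mathsf n(z)=(1+z)^p-1-pz$ for $|z|\le\frac12$, and let $N(\phi)=\gamma^2w^p\,\mathsf n(\phi/w)$. Thus
\begin{equation}\label{N}
N(\phi)=f(w+\phi)-f(w)-f'(w)\phi\qquad\hbox{where }|\phi|\le w/2 .
\end{equation}
Finally we fix the width $T$ of the layer and a small exponent $\beta>0$ by
\begin{equation}\label{T}
K=(2n+10)/\gamma,\qquad T(y)=K\log\rho(y),\qquad 8\beta<p-1,\qquad 16K\gamma\beta\le1 .
\end{equation}

\subsection{Geometric background}

Let $\chi_i$ be a smooth function of $\e r$ on the $i$-th end, equal to $0$ for $\e r\le R_0+1$ and to $1$ for $\e r\ge R_0+2$, extended by zero. Let $D=\e\sum_i\chi_i\pa_\theta$. By \eqref{ends} we have $A=\tO(\e\rb^{-2})$. The coefficients of $\D-\D_0$ on the ends are $\tO(\rb^{-2})$, and those of the second order operator $[\D,D]$ are $\tO(\e\rb^{-2})$.

Let $B(y)$ be the unit ball of $\Sigma$ centered at $y$. For $j\le\min(k,2)$ we use the local norms
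$$[\phi]_{k,j}(y)=\sum_{i\le j}\|w^{\beta-1}D^i\phi\|_{H^{k-i}(B(y)\times\R)} .$$
For functions and tensors on $\Sigma$ we omit the variable $t$ and the factor $w^{\beta-1}$. If $\sw$ is a power of $\rb$, then
\begin{equation}\label{loc}
[\phi]_{k,j}\ls\rb^{\,j}[\phi]_{k,0},\qquad\sup\sw[\phi]_{k,j}\ls\|\sw[\phi]_{k,j}\|,\qquad\sup\rb^{1/2}\sw[\phi]_{k-1,j-1}\la\|\sw[\phi]_{k,j}\| .
\end{equation}
The last bound is the Sobolev inequality in the variable $\theta$.

The Taylor remainders of $N$ are integrals of expressions $\Phi=w^p\,\mathsf n_*(\phi_0/w)\prod_{i=1}^k(\phi_i/w)$, where $1\le k\le4$ and $\mathsf n_*$ is bounded with all its derivatives. They satisfy
\begin{equation}\label{nem}
[\Phi]_{4,j}\ls\prod_{i\ge1}[\phi_i]_{4,j}\quad(j=0,1),\qquad\quad[\Phi]_{4,2}\ls\sum_{i\ge0}[\phi_i]_{4,2}\prod_{i'\ge1,\ i'\ne i}[\phi_{i'}]_{4,1},
\end{equation}
provided $[\phi_0]_{4,j}\ls1$ in the first case and $[\phi_0]_{4,1}\ls1$ in the second. To see this, work on a unit interval in $t$ and use that $H^2,H^3,H^4$ are algebras in dimension three. The chain rule produces at most eight factors, each costing $w^{-\beta}$, and $w^{p-1-8\beta}$ decays exponentially.

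For a function $h$ on $\Sigma$ let $\Sigma_h=\{y+h(y)\nu(y)\}$. Its metric is
\begin{equation}\label{gh}
g_h=g\big((1-hA)\,\cdot\,,(1-hA)\,\cdot\,\big)+dh\otimes dh .
\end{equation}
Let $\nu_h$ be its normal, $A_h$ its shape operator and $H_h={\rm tr}\,A_h$. Near any point, $\Sigma$ scaled down by $\rho$ has uniformly bounded geometry. Hence $\rho A_h$ is a smooth function of $(h/\rho,\n h,\rho\n^2h)$ near zero, and its $j$-th derivatives in $y$ are $O(\rho^{-j})$. The linearization of $H_h$ at $h=0$ is $J=\D+|A|^2$.

In the Fermi coordinates $X_h(y,t)=y+h\nu+t\nu_h$ we have
\begin{equation}\label{fermi}
\D_{\R^3}=\pa_t^2+\D_{g_{h,t}}-H_{h,t}\pa_t,\qquad g_{h,t}=g_h\big((1-tA_h)\,\cdot\,,(1-tA_h)\,\cdot\,\big),\qquad H_{h,t}={\rm tr}\,A_h(1-tA_h)^{-1}.
\end{equation}
By (H1), the normal tube of width $c\,\e^{-1}(1+\log\rb)$ about $\Sigma$ is embedded for some $c>0$. This width is much larger than $\log\rho$. So $X_h$ is an embedding of $\{|t|\le4T\}$ whenever $|h|\ls\log\rho$ and $|\n h|+|\n^2h|\ls\rho^{-1/2}$.

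We measure $h$ by
$$\{h\}(y)=\rho^{-2}\|h\|_{L^2(B(y))}+\rho^{-1}\|\n h\|_{L^2(B(y))}+\|\n^2h\|_{H^6(B(y))} .$$
For $h=\tilde h+\sum_i\chi_i(c_i+c_i'\log\rb)$ with constants $c_i,c_i'$, we set
$$\|h\|_*=\|\rb^{1+\alpha}\{\tilde h\}\|+\e\sum_i(|c_i|+|c_i'|).$$
On balls of radius comparable to $\rho$, apply the rescaled embeddings $H^2\subset L^\infty$ to $\tilde h$ and $H^1\subset L^5$ to $\n\tilde h$. This gives
\begin{equation}\label{hpt}
|h|\ls\e^{-1}\|h\|_*(1+\log\rb),\qquad[\n h]_{7,0}\ls\e^{-1}\|h\|_*\,\rho^{-1}.
\end{equation}

\begin{lem}\label{jac}
On $\Gamma$-invariant functions $J$ has a linear right inverse with $\|J^{-1}c\|_*\ls\|\rb^{1+\alpha}[c]_{6,0}\|$. If $c=\tO(\e^k\rb^{-3})$, then $J^{-1}c=\tO(\e^{k-2})$ and $|J^{-1}c|\ls\e^{k-2}|\log\e|^C(1+\log\rb)$.
\end{lem}

\begin{pf}
We work on $M$. With $\tau=\log r$, on each end $r^2J$ equals $\pa_\tau^2+\pa_\theta^2$ up to coefficients $O(e^{-2\tau})$. The indicial roots are the integers. By the theory of elliptic operators on cylindrical ends \cite{lm}, $(1+r^2)J:e^{\alpha\tau}H^2\to e^{\alpha\tau}L^2$ is Fredholm, and its cokernel consists of the Jacobi fields in $e^{-\alpha\tau}L^2$. These tend to zero, so by (H2) the operator is onto on invariant functions.

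If the datum lies in $e^{-\alpha\tau}L^2$, we cross the only root in $[-\alpha,\alpha]$, namely zero. On each end the solution is then $c_i+c_i'\tau$ plus an element of $e^{-\alpha\tau}H^2$, with the corresponding bounds. Scaling to $\Sigma$ and applying interior estimates on unit balls gives the first claim. Interior estimates on balls of radius comparable to $\rho$ give the second.
\end{pf}

\subsection{Spectral analysis}

We start with the non-resonant directions.

\begin{lem}\label{ell}
Let $F$ grow at most polynomially, with $F(y,\cdot)\perp Z$ for all $y$. Then $\cL\phi=F$ has a unique solution with the same two properties. There is $c_0>0$ such that, for $k\le4$ and $|\n\log\sw|\le c_0$,
$$\|\sw[\phi]_{k+2,j}\|\ls\|\sw[F]_{k,j}\|,\qquad\|\sw\phi\|_{L^2(\Sigma\times\R)}\ls\|\sw F\|_{L^2(\Sigma\times\R)} .$$
If $\sw$ is a power of $\rb$, then also $\sup\sw[\phi]_{k+2,j}\ls\sup\sw[F]_{k,j}$. The same holds for $\cL_0$ on $\R^2\times\R$.
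\end{lem}

\begin{pf}
The operator $-\cL$ is coercive on such functions, and it remains so after conjugation by $\sw$. This gives existence, uniqueness and the $L^2$ bound. Write the equation as
$$(\D+\pa_t^2-\gamma^2)\phi=F-p\gamma^2w^{p-1}\phi+b(\phi)w' .$$
For small $c_0$, the operator on the left stays negative definite after conjugation by $\sw(y)\cosh(ct)$, for any $c\le(1-\beta)\gamma$. Each use of this fact improves the decay in $t$ by a factor $w^{p-1}$, until $w^{1-\beta}$ is reached. Interior estimates and commutation with $D$ give the local norms. For the supremum at a point $y$, use the weight $\sw\,e^{-c_0{\rm dist}(\cdot,y)/2}$.
\end{pf}

The same argument in the variable $t$ alone shows that $L^{-1}$ preserves the classes $\tO_w(\sw)$. For the resonant direction we need two published results.
\begin{itemize}
\item[(A)] (Chen, Erchenko and Gogolev \cite[Theorem A]{ceg}.) A compact surface with strictly convex boundary, no conjugate points and hyperbolic trapped set embeds isometrically in a closed surface with Anosov geodesic flow.
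\item[(B)] (Dyatlov, Jin and Nonnenmacher \cite[Theorem 2]{djn}.) Let $U$ be a non-empty open set in a closed connected surface with Anosov geodesic flow. For large $\lambda$ and all $v\in H^2$,
$$\|v\|_{L^2}\le C\|v\|_{L^2(U)}+C\lambda^{-1}\log\lambda\,\|(\D+\lambda^2)v\|_{L^2}.$$
\end{itemize}
For large $R$, (A) applies to $M\cap\{r\le R\}$. Indeed, the boundary is strictly convex by \eqref{ends}. The curvature is non-positive, so there are no conjugate points. Its zeros are isolated, being the branch points of the Gauss map. Hence every trapped geodesic meets the region of negative curvature within a uniform time. The cone $\{jj'\ge0\}$ of normal Jacobi fields along such geodesics is therefore strictly invariant, and the trapped set is hyperbolic, as in \cite{eb}. Taking $U$ outside $M\cap\{r\le R\}$, we find
\begin{equation}\label{djn}
\lambda\|v\|_{L^2(M)}\le C_R\log\lambda\,\|(\D_M+\lambda^2)v\|_{L^2(M)}\qquad\hbox{if }{\rm supp}\,v\subset\{r<R\}.
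\end{equation}

\begin{pro}\label{lap}
On $\Sigma$ the operator $\D+1$ has a real linear right inverse $F\mapsto e$ with
$$\|\rb^{-s_0}[e]_{6,2}\|\ls\e^{-1}|\log\e|^C\,\|\rb^{s_0}[F]_{4,2}\| .$$
\end{pro}

\begin{pf}
We first work on $M$, where $\rb=(1+r^2)^{1/2}$, and we use $L^2(M)$ norms. Let $\lambda=\e^{-1}$ and $0<\tau\le1$. Suppose that $v\in H^2$ and $(\D_M+\lambda^2+i\tau)v=F$. Put
$$\mathcal F=\|\rb^{s_0}F\|,\qquad\mathcal V=\|\rb^{-s_0}\n v\|+\lambda\|\rb^{-s_0}v\| .$$
Multiplying by $\bar v$ gives $\tau\|v\|^2\le\mathcal F\mathcal V/\lambda$ and $\|\n v\|^2\le\lambda^2\|v\|^2+\mathcal F\mathcal V/\lambda$. Hence $\tau\|v\|\,\|\n v\|\ls\mathcal F\mathcal V$.

Let $\Psi(r)$ vanish for $r\le R_1$, with $\Psi'=\exp(-(r-R_1)^{-\sigma})$ for $r>R_1$. Then $\Psi''\ge\sigma r^{-1-\sigma}\Psi'$. The Christoffel symbols on the ends are $O(r^{-3})$, so $\n^2\Psi\ge c\,\rb^{-2s_0}\Psi'g$ if $R_1$ is large. The Morawetz identity
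$${\rm Re}\int(\D_Mv+\lambda^2v)(2\n\Psi\cdot\n\bar v+\bar v\,\D_M\Psi)=-2\int\n^2\Psi(\n v,\n\bar v)+\frac12\int|v|^2\D_M^2\Psi$$
now yields
$$\int_{r\ge R_1+1}\rb^{-2s_0}|\n v|^2\ls\lambda^{-2}\mathcal V^2+\mathcal F\mathcal V .$$
Next multiply the equation by $a\bar v$, where $a$ is smooth and $|a|+|\D_Ma|\ls\rb^{-2s_0}$. This shows that $|\int a(|\n v|^2-\lambda^2|v|^2)|$ obeys the same bound. Let $\mathcal V_1$ be defined as $\mathcal V$, with integrals over $\{r\ge R_1+2\}$. We obtain
$$\mathcal V_1^2\ls\lambda^{-2}\mathcal V^2+\mathcal F\mathcal V,\qquad\mathcal V\ls\lambda\|\rb^{-s_0}v\|+\mathcal F .$$
Apply \eqref{djn} to $v$, cut off between $r=R_1+2$ and $r=R_1+3$. This gives $\mathcal V\ls\log\lambda\,(\mathcal F+\mathcal V_1)$, and therefore $\mathcal V\ls(\log\lambda)^2\mathcal F$.

On $\Sigma$, this says that $v=(\D+1+i\tau\e^2)^{-1}F$ satisfies $\|\rb^{-s_0}v\|\ls\e^{-1}|\log\e|^2\|\rb^{s_0}F\|$, uniformly in $\tau$. Interior estimates give the bound for $[v]_{6,0}$. Since $\tau>0$, solutions of polynomial growth are unique. So $Dv$ is obtained by applying the same resolvent to $DF+[\D,D]v$. The commutator has coefficients $\tO(\e\rb^{-2})$ and $2s_0<2$, so we lose only powers of $|\log\e|$. The same applies to $D^2v$. Finally, take a weak limit of the resolvents along a sequence $\tau\to0$, and then its real part.
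\end{pf}

\section{Asymptotic analysis}\label{s3}

We first solve the equation near $\Sigma$ to high order and invert its linearization on rapidly decaying data. We then treat the nonlinear terms which do not decay rapidly.

\subsection{Approximate solutions and the linearized operator}

Define
$$\mathcal B_h=\chi\Big(\frac t{2T}\Big)\big[\D_{g_{h,t}}-\D_{g_h}-(H_{h,t}-H_h)\pa_t\big]$$
and
\begin{equation}\label{S}
S(\phi,h)=\Big(\cL\phi+(\D_{g_h}-\D)\phi-b(\phi)\pa_t\phi+\mathcal B_h(w+\phi)+N(\phi),\ \ H_h-b(\phi)\Big).
\end{equation}
Suppose that the second component vanishes. By \eqref{N} and \eqref{fermi}, the first one then equals $\D_{\R^3}v+f(v)$ for $v=w+\phi$, wherever $|t|\le2T$ and $|\phi|\le w/2$. The principal part of $S$ is
$$S_0(\phi,h)=(\cL\phi,\ Jh-b(\phi)).$$

Regard $g_h$ and $A_h$ as independent variables. Then $\mathcal B_h$ vanishes for $A_h=0$, and it is unchanged by $(t,A_h)\mapsto(-t,-A_h)$. So the part of $\mathcal B_h$ which preserves parity in $t$ vanishes to second order in $(A_h,\n A_h)$. Moreover
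\begin{equation}\label{Bw}
\mathcal B_hw=-\chi\Big(\frac t{2T}\Big)\big(t\,{\rm tr}\,A_h^2+O(t^2|A_h|^3)\big)w' .
\end{equation}

For $k\ge2$, we say that $(\phi,h)\in\mathcal C_k$ if
$$\phi^\ev=\tO_w(\e^k\rb^{-3}),\qquad\phi^\od=\tO_w(\e^{k+1/2}\rb^{-3}),\qquad h=\tO(\e^{k-3/2}).$$
In the next lemma, $\mathcal O(\sw)\phi$ is a linear combination of derivatives of $\phi$ of order at most two, with coefficients $\tO(\sw)$, and of $b(\phi)$, with coefficient $\tO_w(\sw)$. Similarly, $\mathcal O(\sw)h$ is a combination of $\rho^{-2}h,\rho^{-1}\n h,\n^2h,\n^3h$ with coefficients $\tO_w(\sw)$. In the second component of $S$ the coefficients are $\tO(\sw)$, independent of $t$, and $\n^3h$ is absent.

\begin{lem}\label{diff}
At a point $(\phi^0,h^0)\in\mathcal C_2$, the differential of $S-S_0$ maps $(\phi,h)$ to $(F,c)$, where
\begin{align*}
F^\ev&=\mathcal O(\e^{3/2}\rb^{-2})\phi^\ev+\mathcal O(\e\rb^{-2})\phi^\od+\mathcal O(\e\rb^{-2})h,\\
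F^\od&=\mathcal O(\e\rb^{-2})\phi^\ev+\mathcal O(\e^{3/2}\rb^{-2})\phi^\od+\mathcal O(\e^2\rb^{-2})h,\\
c&=\mathcal O(\e^{3/2}\rb^{-1})h .
\end{align*}
\end{lem}

\begin{pf}
We have $A_{h^0}=\tO(\e\rb^{-2})$ and, by \eqref{gh}, $g_{h^0}-g=\tO(\e^{3/2}\rb^{-2})$. Also $\phi^0=\tO_w(\e^2\rb^{-3})$. Together with the parity of $\mathcal B_h$, this gives the terms in $\phi$.

The variations of $A_h$ and $g_h$ are combinations of $\rho^{-2}h,\rho^{-1}\n h,\n^2h$, with coefficients $\tO(1)$ and $\tO(\rho)$ respectively. The variation of $g_h$ multiplies only $y$-derivatives of $\phi^0$, which gain a factor $\rho^{-1}$. So all terms containing $\phi^0$ are $\mathcal O(\e^2\rb^{-3})h$. The remaining term comes from \eqref{Bw}, and its leading part is even in $t$.

Finally, $\rho(H_h-Jh)$ vanishes to second order in $(h/\rho,\n h,\rho\n^2h)$. At $h^0$ these quantities are $\tO(\e^{3/2}\rb^{-1})$, which gives the formula for $c$.
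\end{pf}

The norm for rapidly decaying data is
$$\|(F,c)\|_Y=\|\rb^{s_0}[F^\ev]_{4,2}\|+\|\rb^{1+\alpha}[F^\od]_{4,0}\|+\|\rb^{1+\alpha}[c]_{6,0}\| .$$
We abbreviate $\|(F,0)\|_Y$ to $\|F\|_Y$.

\begin{pro}\label{app}
There is $(\phi^0,h^0)\in\mathcal C_2$ with $\|S(\phi^0,h^0)\|_Y\le\e^n$ and $|h^0|\ls\e^{3/4}(1+\log\rb)$.
\end{pro}

\begin{pf}
Let $\mathcal C_k'$ be the class of pairs $(F,c)$ with $F^\ev=\tO_w(\e^k\rb^{-3})$, $F^\od=\tO_w(\e^{k+1/2}\rb^{-3})$ and $c=\tO(\e^{k+1/2}\rb^{-3})$. By Lemma \ref{jac}, the operator $S_*(\phi,h)=(L\phi,Jh-b(\phi))$ has a right inverse mapping $\mathcal C'_k$ to $\mathcal C_k$. By Lemma \ref{diff}, and because $\D$ gains a factor $\rho^{-2}$, the differential of $S-S_*$ at points of $\mathcal C_2$ maps $\mathcal C_k$ to $\mathcal C'_{k+1/2}$.

Define $z_0=0$ and $z_{j+1}=-S_*^{-1}(S-S_*)(z_j)$. The principal curvatures of $\Sigma$ are opposite, so $H_{0,t}$ is odd in $t$. Hence $S(0,0)=(\mathcal B_0w,0)$ is even and lies in $\mathcal C_2'$. Thus $z_1\in\mathcal C_2$, and its second component is zero. By induction,
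$$z_{j+1}-z_j\in\mathcal C_{2+j/2},\qquad S(z_{j+1})=(S-S_*)(z_{j+1})-(S-S_*)(z_j)\in\mathcal C'_{2+(j+1)/2}.$$
Since $\|\rb^{\alpha-2}(\log\rho)^C\|\ls\e^{-2}$, we may take $(\phi^0,h^0)=z_{2n+2}$. The bound on $h^0$ follows from the last estimate of Lemma \ref{jac}, applied to the increments with $j\ge1$.
\end{pf}

Let $\fL$ be the differential of $S$ at $(\phi^0,h^0)$. We put
$$\|(\phi,h)\|_\od=\|\rb^{1+\alpha}[\phi^\od]_{6,0}\|+\|h\|_* .$$

\begin{pro}\label{inv}
The operator $\fL$ has a linear right inverse $\mathfrak T$ such that $(\phi,h)=\mathfrak T(F,c)$ satisfies
$$\|\rb^{-s_0}[\phi^\ev]_{6,2}\|+\|\cL\phi^\ev\|_Y+\|(\phi,h)\|_\od\la\|(F,c)\|_Y .$$
Moreover, for all $(\phi,h)$,
\begin{equation}\label{coup}
\|(\fL-S_0)(\phi,h)\|_Y\ls\|\rb^{-s}[\phi^\ev]_{6,2}\|+\|(\phi,h)\|_\od .
\end{equation}
\end{pro}

\begin{pf}
Call $x_1,x_2$ the two terms on the right of \eqref{coup}. For a pair $(F,c)$, call $y_1$ the first term in its $Y$ norm and $y_2$ the sum of the other two. Lemma \ref{diff} shows that $(\fL-S_0)(\phi,h)$ satisfies
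$$y_1\ls|\log\e|^C(\e^{3/2}x_1+\e\,x_2),\qquad y_2\ls|\log\e|^C(\e\,x_1+\e^{3/2}x_2).$$
For the terms in $\phi^\ev$ we used $s+s_0<2$ and $s+1+\alpha<2$. For the terms of $F^\ev$ in $\phi^\od$ and $h$, the factor $\rb^{-2}$ pays for the two derivatives $D$, by \eqref{loc}. We also used $\|\rb^{\,k}\{h\}\|\ls\|h\|_*$, valid for $k<1$. This proves \eqref{coup}.

Lemmas \ref{jac} and \ref{ell} and Proposition \ref{lap} give a right inverse $\mathfrak T_0$ of $S_0$ with $x_1\ls\e^{-1}|\log\e|^Cy_1$ and $x_2\ls y_2$. The first bound holds even with $s_0$ in place of $s$. Hence $(\fL-S_0)\mathfrak T_0$ has norm $O(\e^{1/2}|\log\e|^C)$ with respect to $y_1+\e^{1/2}y_2$. Take $\mathfrak T=\mathfrak T_0(I+(\fL-S_0)\mathfrak T_0)^{-1}$.
\end{pf}

\subsection{Resonant modes on the ends}

We work on one end, in the region $r>r_0:=(R_0+3)/\e$, and we set $P=\D_0+1$. For $m\in\mathbb Z$ let $\langle m\rangle=(1+m^2)^{1/2}$ and
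$$\mathsf d=r-\frac{2|m|}{\sqrt3},\qquad\mu=\frac1r+\frac1{\sqrt r+|\mathsf d|},\qquad G=\int_{\max(\mathsf d,-r)}^r\frac{d\tau}{\sqrt r+|\tau|},\qquad W=\langle m\rangle^2r^{-\sigma}\exp\Big(\frac{\sigma G}{10}\Big).$$
We have $0\le G\le2\log(1+\sqrt r)$ and $|\pa_rG+(\sqrt r+|\mathsf d|)^{-1}|\le3/r$. Therefore
\begin{equation}\label{W}
\frac1r\le\mu\le\frac2{\sqrt r},\qquad r^{-\sigma}\le\frac W{\langle m\rangle^2}\ls r^{-9\sigma/10},\qquad\frac{\sigma\mu}{10}\le-\frac{\pa_rW}W\le\frac{3\sigma\mu}2 .
\end{equation}
Both $\mu$ and $W/\langle m\rangle^2$ change by bounded factors when $m$ changes by $O(\sqrt r)$. Their logarithmic derivatives in $r$ are $O(r^{-1/2})$. For $v=\sum v_m(r)e^{im\theta}$ we define
$$\|v\|_\pm^2=\sum_m\int_{r_0}^\infty\mu^{\pm1}W^2|v_m|^2\,r\,dr,\qquad\|v\|_0^2=\sum_m\int_{r_0}^\infty W^2|v_m|^2\,r\,dr .$$
Note that $\|\mu v\|_-=\|v\|_+$, where functions of $(r,m)$ act as Fourier multipliers. Caccioppoli's inequality, applied to each mode, gives
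\begin{equation}\label{cac}
\|1_{\{r>r_0+1\}}\,v_r\|_+\ls\|v\|_++\|Pv\|_+ .
\end{equation}

\begin{lem}\label{flat}
{\rm(i)} The equation $Pv=F_0+\pa_rF_1$ has a solution in $\{r>r_0\}$, linear in $(F_0,F_1)$, with $\|v\|_+\ls\|F_0\|_-+\|F_1\|_-$.

{\rm(ii)} For $|m|\le\frac9{10}r$, every solution of this equation satisfies
$$r|v_m(r)|^2\ls\int_r^{2r}\Big(\frac{|v_m|^2+|v_m'|^2}\tau+\tau\big(|F_{0,m}|^2+|F_{1,m}|^2\big)\Big)\tau\,d\tau .$$
\end{lem}

\begin{pf}
(i) Let $y\in C_c^\infty(r_0,\infty)$ be real. Put $Q=W^{-2}$, $\kappa=m^2-\frac14$ and $F=y''+(1-\kappa/r^2)y$. Integrating the derivative of $Q\big(y'^2+(1-\kappa/r^2)y^2\big)$, we get
$$\int\Big(Q'y'^2+\Big[Q'+\frac\kappa{r^2}\Big(\frac{2Q}r-Q'\Big)\Big]y^2\Big)dr=-2\int QFy'\,dr .$$
We claim that the square bracket is at least $Q'/5$. For $m=0$ this holds because $r$ is large. For $m\ne0$ it is clear where $Q'\le2Q/r$. Where $Q'>2Q/r$, \eqref{W} gives $|\mathsf d|<r/60$, hence $\kappa/r^2<4/5$, and the claim follows again.

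Since $Q'\ge\sigma\mu Q/5$, we deduce $\int\mu Q(y^2+y'^2)\ls\int\mu^{-1}QF^2$. Apply this to the real and imaginary parts of $\sqrt r\,\varphi_m$, for a test function $\varphi$. It shows that the functional
$$P\varphi\mapsto\int\big(F_0\varphi-F_1(\varphi_r+\varphi/r)\big)\,dx'$$
is bounded by $C(\|F_0\|_-+\|F_1\|_-)$ in the norm dual to $\|\cdot\|_+$. The Riesz theorem gives $v$.

(ii) Let $\mathcal E=(1-m^2/\tau^2)|v_m|^2+|v_m'-F_{1,m}|^2$. By the equation, on $[r,2r]$
$$|\mathcal E'|+\tau^{-1}\mathcal E\ls\tau^{-1}(|v_m|^2+|v_m'|^2)+\tau(|F_{0,m}|^2+|F_{1,m}|^2).$$
Now $|v_m(r)|^2\ls\mathcal E(r)\le\int_r^{2r}(|\mathcal E'|+r^{-1}\mathcal E)\,d\tau$.
\end{pf}

Let $R$ range over the numbers $2^jr_0$ with $j\ge3$, and let $U_R=\{R/2\le r\le2R\}$. Fix a dyadic partition $\vartheta_R(r)\ge0$, with $\vartheta_R$ supported in $U_R$ and $|\vartheta_R^{(j)}|\ls R^{-j}$. The sum $\vartheta=\sum\vartheta_R$ is at most $1$, and it equals $1$ for $r\ge8r_0$.

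A function on $U_R$ is {\em low} if it contains only modes $|m|\le6\sqrt R$. It is {\em high} if it contains only modes $|m|\ge\sqrt R$. We split $v=v^\flat+v^\sharp$ by setting $v^\flat_m=\chi(m/\sqrt R)v_m$. This splitting commutes with $P$ and is bounded in $L^\infty$.

\begin{lem}\label{prod}
On $U_R$, each of the norms $\|\cdot\|_\star$ with $\star\in\{+,0,-\}$ satisfies
\begin{align*}
\|uv\|_\star&\ls\|u\|_\infty\|v\|_\star+\|v\|_\infty\|u\|_\star&&\hbox{if $u$ and $v$ are low},\\
\|uv\|_\star&\ls\|u\|_\infty\|v\|_\star&&\hbox{if $u$ is low and $v$ is high}.
\end{align*}
For arbitrary $u,v$ the first bound holds with an extra factor $R^\sigma$ if $\star=0$, and $R^{1/4+\sigma}$ otherwise.
\end{lem}

\begin{pf}
We argue on each circle. The first and last claims follow from the standard product inequality in $H^2(S^1)\cap L^\infty$. Indeed, the weight divided by $\langle m\rangle^2$ is comparable to a constant on low modes, and by \eqref{W} it varies at most by the stated factor overall.

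For the second claim, split $v$ into blocks $v^j$ with modes $j\sqrt R\le|m|<(j+1)\sqrt R$, $j\ge1$. The spectra of the products $uv^j$ have bounded overlap. On the spectrum of $uv^j$, the weight is at most a constant times its minimum on the $j$-th block. It remains to use $\|uv^j\|_{L^2}\le\|u\|_\infty\|v^j\|_{L^2}$.
\end{pf}

For a function $E$ on $\Sigma\times\R$ which is even in $t$, we write
$$E=e(y)Z+E^\perp,\qquad E^\perp(y,\cdot)\perp Z,\qquad\hat e=\int f''(w)Z^2E^\perp dt,\qquad q=Pe\ \hbox{ on the ends}.$$
Our norm for such functions is
\begin{align*}
\tn E={}&\|\rb^{-s}[E]_{6,2}\|+\|\rb^{-2\sigma}[E^\perp]_{6,2}\|+\sup\rb^{1/2-\sigma}[E]_{6,1}+\sup\rb^{1-2\sigma}[E^\perp]_{4,1}\\
&+\sum_{\rm ends}\Big(\|e\|_++\|r^{1/2}q\|_++\|r^{1/2}\hat e\|_++\langle\!\langle e\rangle\!\rangle\Big),
\end{align*}
where
$$\langle\!\langle e\rangle\!\rangle^2=\sup_{r>r_0}\ r^{1-2\sigma}\sum_{|m|\le r/2}\langle m\rangle^4|e_m(r)|^2 .$$
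Let $\mathsf a=\langle\!\langle e\rangle\!\rangle+\|\rb^{-s}[e]_{6,2}\|$. The trace theorem gives $\|e(r,\cdot)\|_{H^2(S^1)}\la\mathsf a\,r^\sigma$. Use this for the modes $|m|>r/2$, and use $\langle\!\langle e\rangle\!\rangle$ for the others. By the Cauchy--Schwarz inequality,
\begin{equation}\label{wie}
|e|+|e_\theta|\la\mathsf a\,r^{-1/2+\sigma},\qquad\|e^\sharp\|_{L^\infty(U_R)}\la\mathsf a\,R^{-5/4+\sigma},\qquad\|\hat e^\sharp\|_{L^\infty(U_R)}\la\tn E\,R^{-5/4+2\sigma}.
\end{equation}
The last bound comes from the trace estimate $\|\hat e(r,\cdot)\|_{H^2(S^1)}\la\tn E\,r^{-1/2+2\sigma}$.

\begin{lem}\label{emb}
For even $E$ one has $\tn E\la\|\rb^{-s_0}[E]_{6,2}\|+\|\cL E\|_Y$.
\end{lem}

\begin{pf}
Normalize the right-hand side to $1$. Lemma \ref{ell} and the bound on $\D-\D_0$ give
$$\|\rb^{s_0}[E^\perp]_{6,2}\|\ls1,\qquad\|\rb^{s_0}[q]_{4,2}\|_{L^2(r>r_0)}\la1 .$$
By \eqref{loc} and the inequality $r^{1/2}\mu^{1/2}W\ls r^{1/4}\langle m\rangle^2$, this controls all terms containing $E^\perp$, $\hat e$ or $q$.

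Let $R'\ge r_0$ be dyadic. For $R'\le r\le2R'$ and $|m|\le\frac9{10}r$, Lemma \ref{flat}(ii) gives $r|e_m(r)|^2\le I_m$, where $I_m$ does not depend on $r$ and $\sum\langle m\rangle^4I_m\la(R')^\sigma$. This bounds $\langle\!\langle e\rangle\!\rangle$. Since $\int_{R'}^{2R'}\mu\,dr\ls\log R'$, these modes contribute $\la(R')^{-4\sigma/5}\log R'$ to $\|e\|_+^2$, which is summable over dyadic $R'$. For $|m|>\frac9{10}r$ we have $\mu^{1/2}W\ls r^{-s_0}\langle m\rangle^2$. Hence $\|e\|_+\la1$.

The pointwise bound for $[e]_{6,1}$ follows from \eqref{wie}, from $[\D e+e]_{4,1}\ls\rb^{-s_0}$, and from interior estimates for $e$ and $De$.
\end{pf}

The part of $N(E)$ which decays too slowly to belong to $Y$ is
$$N_s(E)=\tfrac12f''(w)Z^2e^2+f''(w)Z\,eE^\perp+\tfrac16f'''(w)Z^3e^3 .$$
We switch it off on the annuli where $E$ is too large. Given $\delta>0$, on each end we set
\begin{equation}\label{Th}
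\mathcal M_R=\sup_{U_R}\Big(R^{1/2}(|e|+|e_r|)+R(|q|+|\hat e|)\Big),\qquad\Theta=\sum_R\chi(\mathcal M_R/\delta)\,\vartheta_R(r).
\end{equation}
The next proposition is the main step of the proof.

\begin{pro}\label{key}
Let $\tn E\le\delta\le1$. There is an even function $E_1$ on $\Sigma\times\R$ with
$$\tn{E_1}+\|\cL E_1-\Theta N_s(E)\|_Y\la\delta\,\tn E .$$
On the ball $\tn E\le\delta$, the map $E\mapsto E_1$ is continuous for convergence in $L^2_{loc}$.
\end{pro}

\begin{pf}
In Steps 1 and 2 we fix $R$ with $\mathcal M_R\le2\delta$, and all norms are taken over $U_R$. Put
$$\mathfrak e=\|e\|_++\|e_r\|_++\|r^{1/2}q\|_++\|r^{1/2}\hat e\|_+ .$$
By \eqref{cac}, the sum of $\mathfrak e^2$ over all $R$ is $\ls\tn E^2$.

\medskip\noindent{\bf Step 1: the cubic terms.} We have $\|\cdot\|_-\ls R^{1/2}\|\cdot\|_0$, $\|e\|_0\ls R^{1/2}\mathfrak e$ and $\|\hat e\|_0\le\mathfrak e$. Split each factor of $e\hat e$ and $e^3$ into its $\flat$ and $\sharp$ parts. To the terms with at most one $\sharp$ factor, apply Lemma \ref{prod} with $|e|\ls\delta R^{-1/2}$ and $|\hat e|\ls\delta R^{-1}$. To the other terms, apply the last claim of that lemma together with \eqref{wie}. We obtain
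\begin{equation}\label{cub}
\|e\hat e\|_-+\|e^3\|_-+\|(e^\sharp)^2\|_-\la\delta\,\mathfrak e .
\end{equation}
For instance, $\|(e^\sharp)^2\|_-\la R^{1/2+\sigma}\cdot\delta R^{-5/4+\sigma}\cdot R^{1/2}\mathfrak e$. The same splitting, in the norm $\|\cdot\|_+$, gives
\begin{equation}\label{sq}
\|r^{1/2}e^2\|_+\la\delta\,\mathfrak e .
\end{equation}

\noindent{\bf Step 2: the normal form.} Write $a=e^\flat$, so that $e^2=a(a+2e^\sharp)+(e^\sharp)^2$. Let $\sk=1+r^{-2}\pa_\theta^2$ and $\sk'=-2r^{-3}\pa_\theta^2$. For any function $z$, put
$$v=az+2a_rz_r,\qquad\tilde a=a_{rr}+a,\qquad\tilde z=z_{rr}+\sk z,\qquad C(a,z)=r^{-2}(a_{\theta\theta}z+2a_\theta z_\theta).$$
The Leibniz rule gives
\begin{align*}
(\pa_r^2+\sk)(az)&=-az+2a_rz_r+\tilde az+a\tilde z+C(a,z),\\
(\pa_r^2+\sk)(a_rz_r)&=-a_rz_r+2a\,\sk z-a\tilde z-\tilde a\,\sk z-a_r\sk'z+C(a_r,z_r)+\pa_r(\tilde az_r+a_r\tilde z).
\end{align*}
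Therefore
\begin{equation}\label{nf}
\begin{split}
(\pa_r^2+\sk)v={}&a\,(4\sk-1)z+\tilde a(z-2\sk z)-a\tilde z-2a_r\sk'z\\
&+C(a,z)+2C(a_r,z_r)+2\pa_r(\tilde az_r+a_r\tilde z).
\end{split}
\end{equation}
The symbol of $4\sk-1$ is $\xi=3-4m^2/r^2$, which vanishes at $\mathsf d=0$. We regularize its inverse and choose
$$z=\tfrac13a+2\omega e^\sharp,\qquad\omega(r,m)=\frac\xi{\xi^2+1/r}={\rm Re}\,\frac1{\xi+ir^{-1/2}} .$$
For $|m|\le2r$, the quantity $|\xi|+r^{-1/2}$ is comparable to $(r\mu)^{-1}$. For $|m|\ge2r$, it is comparable to $m^2/r^2$. Hence
\begin{equation}\label{om}
\Big(1+\frac{m^2}{r^2}\Big)|\pa_r^j\omega|\ls r\mu^{1+j}\quad(j=0,1,2),\qquad|1-\xi\omega|\ls r^{1/2}\mu .
\end{equation}

We say that a function has {\em type I} if it is the sum of a low function bounded by $C\delta R^{-1/2}$ and a high function, both with $\|\cdot\|_-\ls R\,\mathfrak e$. It has {\em type II} if $R^{1/2}$ times it has type I. We claim that
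\begin{align*}
&a,\ \ a_r,\ \ z,\ \ z_r,\ \ \sk z,\ \ \frac{z_\theta}r,\ \ \frac{z_{r\theta}}r&&\hbox{have type I},\\
&\tilde a,\ \ \tilde z,\ \ \frac{a_\theta}r,\ \ \frac{a_{r\theta}}r,\ \ \frac{a_{\theta\theta}}{r^2},\ \ \frac{a_{r\theta\theta}}{r^2},\ \ \sk'z,\ \ (4\sk-1)z-(a+2e^\sharp)&&\hbox{have type II}.
\end{align*}
For the low parts we use $\mathcal M_R\le2\delta$, the identity $a_{rr}+\sk a=q^\flat-a_r/r$, and Bernstein's inequality. By the latter, $r^{-1}\pa_\theta$ gains a factor $R^{-1/2}$ on low functions, in $L^\infty$ as well as in $L^2$. For the high parts we use \eqref{om}, $\mu\ls R^{-1/2}$ and $\|\mu\,\cdot\|_-=\|\cdot\|_+$. Here the high part of $\tilde z$ is
$$2\omega(q^\sharp-e_r^\sharp/r)+4\omega_re_r^\sharp+2\omega_{rr}e^\sharp,$$
and the last function in the list equals $\frac43r^{-2}a_{\theta\theta}-2(1-\xi\omega)e^\sharp$. This proves the claim.

Consider a product of two factors, one of which is low. By Lemma \ref{prod}, it has $\|\cdot\|_-\ls\delta\,\mathfrak e$ if the factors have types I and II. It has $\|\cdot\|_-\ls\delta R^{1/2}\mathfrak e$ if both have type I. After subtracting $a(a+2e^\sharp)$, every product on the right of \eqref{nf} is of the first kind. The products in $v$ and $v_r$ are of the second kind, because $a_{rr}=\tilde a-a$ and $z_{rr}=\tilde z-\sk z$. Finally,
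$$P(\vartheta_Rv)=\vartheta_R(\pa_r^2+\sk)v+(2\vartheta_R'+\vartheta_R/r)v_r+(\vartheta_R''+\vartheta_R'/r)v .$$
Together with \eqref{cub}, this gives functions $V=\vartheta_Rv$, $F_0$ and $F_1$, supported in $U_R$, such that
\begin{equation}\label{dec}
\vartheta_Re^2=PV+F_0+\pa_rF_1,\qquad\|F_0\|_-+\|F_1\|_-+\|r^{-1/2}V\|_-+\|r^{-1/2}V_r\|_-\la\delta\,\mathfrak e .
\end{equation}

\noindent{\bf Step 3: the resonant component.} By \eqref{nem},
\begin{equation}\label{Ns}
[\Theta N_s]_{4,1}\ls\delta\tn E\,\rb^{-1+2\sigma},\qquad[\Theta N_s]_{4,2}\ls\delta\,\rb^{-1/2+\sigma}[E]_{6,2} .
\end{equation}
The last two terms of $N_s$ satisfy the better bound $[\,\cdot\,]_{4,2}\ls\delta(\rb^{-1+2\sigma}[E]_{6,2}+\rb^{-1/2+\sigma}[E^\perp]_{6,2})$. We use this, \eqref{sq} and $r^{1/2}\mu^{1/2}W\ls r^{1/4}\langle m\rangle^2$. For functions with values in $L^2(dt)$, we get
\begin{equation}\label{Ns2}
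\|r^{1/2}\Theta N_s\|_+\la\delta\tn E .
\end{equation}

The component of $\Theta N_s$ along $Z$ is $q_1=\Theta(c_2e^2+e\hat e+c_3e^3)$, with constants $c_2,c_3$. Summing \eqref{cub} and \eqref{dec} over $R$, we write $q_1=PV+F_0+\pa_rF_1$ on the whole end. The four norms in \eqref{dec} are now $\la\delta\tn E$. Let $e_1-V$ be the solution given by Lemma \ref{flat}(i). Then $Pe_1=q_1$ and, since $\mu\ls r^{-1/2}$,
$$\|e_1\|_++\|r^{1/2}Pe_1\|_+\la\delta\tn E .$$

The remaining estimates are needed only for $r\ge\frac32r_0$. By \eqref{cac}, $\pa_re_1$ satisfies the same bound as $e_1$. For $|m|\le r/2$, $\mu$ is comparable to $1/r$. We bound $\langle\!\langle e_1-V\rangle\!\rangle$ by Lemma \ref{flat}(ii), and $\langle\!\langle V\rangle\!\rangle$ by \eqref{dec} and the embedding $H^1(r,r+1)\subset L^\infty$. Thus $\langle\!\langle e_1\rangle\!\rangle\la\delta\tn E$. Next, $\mu^{1/2}W\ge r^{-s}\langle m\rangle^2$, so interior estimates and \eqref{Ns} give $\|\rb^{-s}[e_1]_{6,2}\|\la\delta\tn E$. Then \eqref{wie}, \eqref{Ns} and interior estimates give $[e_1]_{6,1}\la\delta\tn E\,\rb^{-1/2+\sigma}$.

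\medskip\noindent{\bf Step 4: conclusion.} Solve $\cL_0E_1^\perp=\Theta N_s-q_1Z$ on $\R^2\times\R$ by Lemma \ref{ell}. By \eqref{Ns},
$$\|\rb^{-2\sigma}[E_1^\perp]_{6,2}\|+\sup\rb^{1-2\sigma}[E_1^\perp]_{6,1}\ls\delta\tn E .$$
Applying the same lemma to each Fourier mode, with the weight $r^{1/2}\mu^{1/2}W$ continued as a constant for $r\le r_0$, we obtain $\|r^{1/2}\hat e_1\|_+\la\delta\tn E$ from \eqref{Ns2}.

Set $E_1=(1-\chi(r/2r_0))(e_1Z+E_1^\perp)$ on each end, and $E_1=0$ elsewhere. The cutoff equals $1$ on the support of $\Theta$. So $\cL E_1-\Theta N_s$ is the sum of $(\D-\D_0)E_1$ and of a commutator supported in $\{r\le4r_0\}$. Since $s+s_0<2$, its $Y$ norm is $\la\delta\tn E$.

If $E$ converges in $L^2_{loc}$ within the ball, it converges locally in $H^5$, with uniformly small tails in $t$. Then each $\mathcal M_R$ converges, and $V,F_0,F_1,\Theta N_s$ converge weakly. The solution operators we used are bounded and linear, so $E_1$ converges weakly. By the uniform bounds it converges in $L^2_{loc}$.
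\end{pf}

\section{Proof of Theorem \ref{main}}\label{s4}

We look for a correction $(\phi,h)$ of $(\phi^0,h^0)$ in the set
$$\mathfrak B=\big\{(\phi,h):\ \tn{\phi^\ev}+\|(\phi,h)\|_\od\le\delta_1\big\},\qquad\delta_1\le\delta\le\e^{10}.$$
We write $E=\phi^\ev$. Define
$$\mathcal Q(\phi,h)=S(\phi^0+\phi,h^0+h)-S(\phi^0,h^0)-\fL(\phi,h)-(\vartheta N_s(E),0).$$

\begin{lem}\label{quad}
On $\mathfrak B$ one has $\|\mathcal Q(\phi,h)\|_Y+\|N(E)-\vartheta N_s(E)\|_Y\la\delta_1^2$.
\end{lem}

\begin{pf}
Each term of $N(E)-N_s(E)$ is of one of three kinds: quadratic in $E^\perp$, cubic with a factor $E^\perp$, or quartic. By \eqref{nem},
$$[N(E)-N_s(E)]_{4,2}\ls\delta_1\big(\rb^{-1+2\sigma}[E^\perp]_{6,2}+\rb^{-3/2+3\sigma}[E]_{6,2}\big).$$
Since $1-\vartheta$ is supported where $\rb\ls1$, this gives the second bound.

In the rest of the proof we omit powers of $\log\rho$, because all exponents below have room to spare. There is a function $\ell\ge0$ with $\|\ell\|+\sup\ell\ls1$ such that $\{\tilde h\}\la\delta_1\rho^{-1-\alpha}\ell$ and
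$$\{h\}+[\phi^\od]_{6,0}\la\delta_1\Lambda,\qquad[E]_{6,2}\la\delta_1\rho^s\ell,\qquad[E]_{6,1}\la\delta_1\Lambda',$$
where
$$\Lambda=\rho^{-2}+\rho^{-1-\alpha}\ell,\qquad\Lambda'=\min(\rho^s\ell,\ \rho^{-1/2+\sigma}).$$
Enlarging $\ell$, we may assume that $\phi^0$ satisfies the bounds stated for $\phi$, without the factor $\delta_1$. We apply Taylor's formula in $\tau$ along the segment $(\Phi,\eta)=(\phi^0+\tau\phi,h^0+\tau h)$. Each $\tau$-derivative brings a factor $\delta_1$, so only the decay of the second derivative has to be checked. Along the segment, $[\pa_\tau^jA_\eta]_{6,0}\la\delta_1^j\Lambda$ for $j\le2$.

The second $\tau$-derivative of $H_\eta$ has $[\,\cdot\,]_{6,0}\la\delta_1^2\rho\Lambda^2$, and $\rho^{2+\alpha}\Lambda^2\in L^2$. This settles the second component of $S$. We write the first one as
$$\cL\Phi+(\D_{g_\eta}-\D)\Phi^\ev+N(\Phi^\ev)+\mathcal R .$$

{\em The term $\mathcal R$.} By the parity properties stated after \eqref{S}, $\mathcal R^\ev$ vanishes to second order in $(A_\eta,\Phi^\od)$. So its contribution has $[\,\cdot\,]_{4,2}\la\delta_1^2\rho^2\Lambda^2$, by \eqref{loc}. This suffices, because
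$$\rho^{s_0+2}\Lambda^2\ls\rho^{s_0-2}+\rho^{s_0-2\alpha}\ell,\qquad s_0<2\alpha<1 .$$
Each term of $\mathcal R^\od$ has a factor $A_\eta$ or $\Phi^\od$, and a second factor among $A_\eta$, $\Phi$ and $g_\eta-g$, possibly differentiated. Here $[g_\eta-g]_{5,0}\la\rho^{-2}$ by \eqref{gh} and \eqref{hpt}. So its contribution has $[\,\cdot\,]_{4,0}\la\delta_1^2\Lambda(\Lambda+\Lambda')$. This suffices too, because
$$\rho^{1+\alpha}\Lambda(\Lambda+\Lambda')\ls\rho^{\alpha-3}+(\rho^{\alpha+s-1}+\rho^{-1/2+\sigma})\ell,\qquad\alpha+s<1 .$$

{\em The metric term.} The function $h-\tilde h$ is radial on the ends. Hence \eqref{hpt} gives
$$[\n h]_{5,0}\la\delta_1\rho^{-1},\qquad[\n h]_{5,1}\la\delta_1(\rho^{-1}+\rho^{-\alpha}\ell),\qquad[\n h]_{5,2}\la\delta_1(\rho^{-1}+\rho^{1-\alpha}\ell),$$
as well as $[h]_{5,1}\la\delta_1$ and $[h]_{5,2}\la\delta_1(1+\rho^{1-\alpha}\ell)$. By \eqref{gh}, for $j\le2$,
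$$[\pa_\tau^j(g_\eta-g)]_{5,1}\la\delta_1^j\rho^{-1-\alpha},\qquad[\pa_\tau^j(g_\eta-g)]_{5,2}\la\delta_1^j(\rho^{-2}+\rho^{-\alpha}\ell).$$
By the Leibniz rule, the contribution of $(\D_{g_\eta}-\D)\Phi^\ev$ has
$$[\,\cdot\,]_{4,2}\la\delta_1^2(\rho^{s-1-\alpha}+\rho^{-\alpha-1/2+\sigma})\ell .$$
Both exponents are smaller than $-s_0$.

{\em The term $N(\Phi^\ev)$.} Its Taylor remainder differs from $N(E)$ by a term with two factors $E$ and one factor $(\phi^0)^\ev$. By \eqref{nem} and \eqref{loc}, this term has $[\,\cdot\,]_{4,2}\la\delta_1^2\rho^{-2+2\sigma}$, and $\rho^{s_0-2+2\sigma}\in L^2$.
\end{pf}

We next extend the solution to $\R^3$, by an inner--outer decomposition like the one in \cite{dkw0,dkw}. For $(\phi,h)\in\mathfrak B$ we use the coordinates $X_{h^0+h}$ on $\{|t|\le4T\}$, and we put $v=w+\phi^0+\phi$. In this region $w^{-\beta}\ls\rho^{1/4}$ by \eqref{T}. Hence
\begin{equation}\label{rel}
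v/w-1=o(1)\quad\hbox{in $H^6$ on unit balls of $\{|t|\le4T\}$, uniformly as }\e\to0 .
\end{equation}
Let $\zeta=\chi(t/T)$ and $\zeta_0=\chi(8t/T)$, extended by zero to $\R^3$. Set $\hat f(u)=\gamma^2u_+^p$ and
$$\mathcal G=\zeta_0\big(\hat f(v+\psi)-\hat f(v)\big).$$
The function $u=\zeta v+\psi$ solves $\D_{\R^3}u-\gamma^2u+\hat f(u)=0$ provided that
\begin{align}
S(\phi^0+\phi,h^0+h)+(\mathcal G,0)&=0,\label{in}\\
(\D_{\R^3}-\gamma^2)\psi&=-[\D_{\R^3},\zeta]v+\zeta\hat f(v)-\hat f(\zeta v+\psi)+\mathcal G .\label{out}
\end{align}

\begin{lem}\label{outer}
For $(\phi,h)\in\mathfrak B$, equation \eqref{out} has a unique solution with $|\psi|+|\n\psi|\ls\rho^{-\gamma K}$. It satisfies $\|\mathcal G\|_Y\le\e^n$. The term $\mathcal G$ depends continuously on $(\phi,h)$ in $L^2_{loc}$.
\end{lem}

\begin{pf}
For $\psi=0$ the right-hand side of \eqref{out} is supported in $\{T\le|t|\le2T\}$, and by \eqref{rel} it is $O(\rho^{-\gamma K})$. Where $\zeta_0=1$ it does not depend on $\psi$. Elsewhere its Lipschitz constant in $\psi$ is $O((\zeta v+|\psi|)^{p-1})=o(1)$. The operator $(\D_{\R^3}-\gamma^2)^{-1}$ and its gradient are bounded on $\rho^{-\gamma K}L^\infty$. So the contraction principle gives $\psi$.

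For $|t|\le T/2$ we have $|\psi|/w\ls\rho^{-\gamma K/2}$. There the right-hand side equals $-(1-\zeta_0)\gamma^2v^p((1+\psi/v)^p-1)$, which is smooth in $\psi/v$. Interior estimates and \eqref{rel} give the same bound for $\psi/w$ in $H^4$, on unit balls meeting the support of $\zeta_0$. Thus $[\mathcal G]_{4,0}\ls\rho^{-n-5}$, and $\|\mathcal G\|_Y\le\e^n$ follows from \eqref{loc}. Continuity follows from local compactness and the uniqueness of $\psi$.
\end{pf}

We will first solve \eqref{in} with $\Theta$ in place of $\vartheta$, that is,
\begin{equation}\label{trunc}
\fL(\phi,h)+S(\phi^0,h^0)+\mathcal Q(\phi,h)+(\mathcal G+\Theta N_s(E),0)=0 .
\end{equation}
The next lemma will show that this truncation has no effect.

\begin{lem}\label{amp}
If $(\phi,h)\in\mathfrak B$ solves \eqref{trunc}, then $\mathcal M_R\la\delta_1$ for all $R$ and on every end.
\end{lem}

\begin{pf}
We may assume $\e^n\le\delta_1$, as will be the case below. By \eqref{coup} and Lemmas \ref{quad} and \ref{outer}, the even part of \eqref{trunc} reads
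\begin{equation}\label{Eeq}
\cL E+\Theta N(E)=F,\qquad\|F\|_Y\la\delta_1 .
\end{equation}
Fix an end and an angle $\theta$. Along the corresponding ray,
$$E_{rr}+\frac{E_r}r+E_{tt}+f'(w)E+\Theta N(E)=F_*,\qquad F_*=F+(\D_0-\D)E-\frac{E_{\theta\theta}}{r^2} .$$
Let $|\cdot|_t$ be the norm of $L^2(dt)$. We claim that
\begin{equation}\label{ray}
\int_{r_0}^\infty r^{1/2}|F_*|_t\,dr\la\delta_1 .
\end{equation}
For the first two terms of $F_*$, use the Sobolev inequality in $\theta$, the Cauchy--Schwarz inequality, and $2s_0>1$. For the last one, use $|E_{\theta\theta}|_t\la[E]_{6,2}$. The integral of $\rb^{-2s}[E]_{6,2}^2$ along the ray is $\ls\delta_1^2$, and $r^{2s-3}$ is integrable. This proves \eqref{ray}.

Let $\widehat N$ be the primitive of $N$ which vanishes at zero, and set
$$\mathcal H(r)=\int_\R\Big(\tfrac12E_r^2-\tfrac12E_t^2+\tfrac12f'(w)E^2+\Theta\widehat N(E)\Big)dt .$$
Write $\approx$ for equality up to terms $\la\delta_1^2r^{-3/2+3\sigma}$. We use the pointwise bounds in $\tn E$ and $|\Theta'|\ls1/r$. They give
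$$\mathcal H\approx\tfrac12(e_r^2+e^2),\qquad r\mathcal H'\approx-e_r^2+r\int F_*E_r\,dt,\qquad e\,e_{rr}\approx-e^2+e\int F_*Z\,dt .$$
Consequently the quadratic terms cancel in the derivative of $I=r\mathcal H+\frac12ee_r$. With $\mathcal A^2=r(e^2+e_r^2)$, we find
$$|I'|\la\delta_1^2r^{-3/2+3\sigma}+r^{1/2}|F_*|_t\,(\mathcal A+\delta_1).$$
Also $|I(r_0)|+|I-\frac12\mathcal A^2|\la\delta_1^2$. By \eqref{ray}, the supremum $\mathcal A_*$ of $\mathcal A$ over any bounded interval $[r_0,r]$ satisfies $\mathcal A_*^2\la\delta_1^2+\delta_1\mathcal A_*$. Hence
\begin{equation}\label{sharp}
|e|+|e_r|\la\delta_1r^{-1/2},
\end{equation}
uniformly in $\theta$.

By \eqref{sharp} and the last inequality in \eqref{loc}, we now have $|F|+|\Theta N(E)|\la\delta_1\rho^{-1}$, both in the norm $|\cdot|_t$ and in $[\,\cdot\,]_{0,0}$. The component of \eqref{Eeq} along $Z$ gives $|q|\la\delta_1/r$. The other component and Lemma \ref{ell} give $|\hat e|\ls[E^\perp]_{2,0}\la\delta_1/r$.
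\end{pf}

\begin{pf}[ of Theorem \ref{main}]
For $(\phi,h)\in\mathfrak B$, let $E_1$ be given by Proposition \ref{key}. Define
$$\mathfrak F(\phi,h)=-(E_1,0)-\mathfrak T\Big(S(\phi^0,h^0)+\mathcal Q(\phi,h)+(\mathcal G+\Theta N_s(E),0)-\fL(E_1,0)\Big).$$
A fixed point of $\mathfrak F$ solves \eqref{trunc}. We apply Propositions \ref{app}, \ref{inv} and \ref{key} and Lemmas \ref{emb}, \ref{quad} and \ref{outer}. In the norm defining $\mathfrak B$, they bound $\mathfrak F(\phi,h)$ by
$$C\e^{-d}(\e^n+\delta\delta_1).$$
Enlarging $d$, we may assume that $d\ge10$ and that Lemma \ref{amp} gives $\mathcal M_R\le C\e^{-d}\delta_1$. Since $d$ does not depend on $n$, we can choose
$$\delta=\e^{d+1},\qquad\delta_1=\e^{2d+2},\qquad n=3d+3 .$$
Then $\e^n\le\delta_1$, and $\mathfrak F$ maps $\mathfrak B$ into itself for all small $\e$.

The set $\mathfrak B$ is convex. It is compact in $L^2_{loc}$, by Rellich's theorem and the lower semicontinuity of the norms. On $\mathfrak B$, convergence in $L^2_{loc}$ implies local convergence of $\phi$ in $H^5$ and of $h$ in $H^7$. So the argument of $\mathfrak T$ converges in the sense of distributions, and being bounded it converges weakly in $Y$. Since $\mathfrak T$ is bounded and linear, $\mathfrak F$ is continuous. The Schauder--Tychonoff theorem gives a fixed point.

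At the fixed point $\mathcal M_R\le C\e^{d+2}\le\delta$ for all $R$. Hence $\Theta=\vartheta$ by \eqref{Th}, and \eqref{in} holds. So $u=\zeta v+\psi$ is a bounded solution of $\D_{\R^3}u-\gamma^2u+\gamma^2u_+^p=0$, and $u_+\not\equiv0$. Therefore $u=\gamma^2(\gamma^2-\D_{\R^3})^{-1}u_+^p$ is positive, and it is then smooth.

Let $h_\e=h^0+h$ and $\Sigma_\e=\Sigma_{h_\e}$. By Proposition \ref{app} and \eqref{hpt}, $|h_\e|\ls\e^{3/4}(1+\log\rb)$. For $|t|\le2T$, the distance to $\Sigma_\e$ is $|t|$. In $\{|t|\le T\}$ we have
$$u-w(t)=\phi^0+eZ+E^\perp+\phi^\od+\psi .$$
This is $O(\e^{3/2}\rb^{-1/2})$, by the definition of $\mathfrak B$ and the bound on $\mathcal M_R$. Its gradient is $O(\e^{3/2})$. Outside $\{|t|\le T\}$, both $u$ and $w({\rm dist}(\cdot,\Sigma_\e))$ are $O(\rho^{-2})$. Undoing the fixed dilation of Section \ref{s2} gives the statement.
\end{pf}

\begin{thebibliography}{99}
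\small
\bibitem{al} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, Invent. Math. 145 (2001).
\bibitem{amn} A. Ambrosetti, A. Malchiodi, W.-M. Ni, Singularly perturbed elliptic equations with symmetry: existence of solutions concentrating on spheres I, Comm. Math. Phys. 235 (2003).
\bibitem{ceg} D. Chen, A. Erchenko, A. Gogolev, Riemannian Anosov extension and applications, J. \'Ec. polytech. Math. 10 (2023); arXiv:2009.13665.
\bibitem{co} C. J. Costa, Example of a complete minimal immersion in $\R^3$ of genus one and three embedded ends, Bol. Soc. Brasil. Mat. 15 (1984).
\bibitem{da} E. N. Dancer, New solutions of equations on $\R^n$, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 30 (2001).
\bibitem{dkpw} M. del Pino, M. Kowalczyk, F. Pacard, J. Wei, The Toda system and multiple-end solutions of autonomous planar elliptic problems, Adv. Math. 224 (2010).
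\bibitem{dkw0} M. del Pino, M. Kowalczyk, J. Wei, Concentration on curves for nonlinear Schr\"odinger equations, Comm. Pure Appl. Math. 60 (2007).
\bibitem{dkw} M. del Pino, M. Kowalczyk, J. Wei, Entire solutions of the Allen--Cahn equation and complete embedded minimal surfaces of finite total curvature in $\R^3$, J. Differential Geom. 93 (2013).
\bibitem{djn} S. Dyatlov, L. Jin, S. Nonnenmacher, Control of eigenfunctions on surfaces of variable curvature, J. Amer. Math. Soc. 35 (2022); arXiv:1906.08923.
\bibitem{eb} P. Eberlein, When is a geodesic flow of Anosov type? I, J. Differential Geom. 8 (1973).
\bibitem{ev} G. Ev\'equoz, Existence and asymptotic behavior of standing waves of the nonlinear Helmholtz equation in the plane, arXiv:1606.00788.
\bibitem{ghsz} J. Gell-Redman, A. Hassell, J. Shapiro, J. Zhang, Existence and asymptotics of nonlinear Helmholtz eigenfunctions, arXiv:1908.04890.
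\bibitem{gnn} B. Gidas, W.-M. Ni, L. Nirenberg, Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$, Adv. in Math. Suppl. Stud. 7a (1981).
\bibitem{hn} N. Hayashi, P. I. Naumkin, Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations, Amer. J. Math. 120 (1998).
\bibitem{hm} D. Hoffman, W. H. Meeks III, Embedded minimal surfaces of finite topology, Ann. of Math. 131 (1990).
\bibitem{kw} M. K. Kwong, Uniqueness of positive solutions of $\D u-u+u^p=0$ in $\R^n$, Arch. Rational Mech. Anal. 105 (1989).
\bibitem{lm} R. B. Lockhart, R. C. McOwen, Elliptic differential operators on noncompact manifolds, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 12 (1985).
\bibitem{mmw} F. Mahmoudi, A. Malchiodi, J. Wei, Transition layer for the heterogeneous Allen--Cahn equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008).
\bibitem{msy} F. Mahmoudi, F. S. S\'anchez, W. Yao, On the Ambrosetti--Malchiodi--Ni conjecture for general submanifolds, J. Differential Equations 258 (2015).
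\bibitem{ma} A. Malchiodi, Some new entire solutions of semilinear elliptic equations on $\R^n$, Adv. Math. 221 (2009).
\bibitem{mm} A. Malchiodi, M. Montenegro, Multidimensional boundary layers for a singularly perturbed Neumann problem, Duke Math. J. 124 (2004).
\bibitem{mmp} R. Mandel, E. Montefusco, B. Pellacci, Oscillating solutions for nonlinear Helmholtz equations, arXiv:1702.03727.
\bibitem{mo} F. Morabito, Index and nullity of the Gauss map of the Costa--Hoffman--Meeks surfaces, Indiana Univ. Math. J. 58 (2009).
\bibitem{na} S. Nayatani, Morse index and Gauss maps of complete minimal surfaces in Euclidean 3-space, Comment. Math. Helv. 68 (1993).
\bibitem{sw} S. Santra, J. Wei, New entire positive solution for the nonlinear Schr\"odinger equation: coexistence of fronts and bumps, Amer. J. Math. 135 (2013).
\bibitem{sc} R. Schoen, Uniqueness, symmetry, and embeddedness of minimal surfaces, J. Differential Geom. 18 (1983).
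\bibitem{sh} J. Shatah, Normal forms and quadratic nonlinear Klein--Gordon equations, Comm. Pure Appl. Math. 38 (1985).
\bibitem{wwy} L. Wang, J. Wei, J. Yang, On Ambrosetti--Malchiodi--Ni conjecture for general hypersurfaces, Comm. Partial Differential Equations 36 (2011).
\bibitem{wei} J. Wei, Geometrization program of semilinear elliptic equations, AMS/IP Stud. Adv. Math. 51 (2012).
\end{thebibliography}

\end{document}
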